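\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumerate}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\C}{\mathbb C}\newcommand{\bP}{\mathbb P}
\newcommand{\fA}{\mathfrak A}\newcommand{\fE}{\mathfrak E}
\newcommand{\B}{\mathcal B}\newcommand{\E}{\mathcal E}\newcommand{\cS}{\mathcal S}
\newcommand{\cR}{\mathcal R}\newcommand{\cD}{\mathcal D}\newcommand{\cH}{\mathcal H}
\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\Per}{Per}\DeclareMathOperator{\Rep}{Rep}
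\newcommand{\BrPic}{\mathrm{BrPic}(\mathrm{Vec}_G)}

\title{The Homotopy Groups of a Topologically Ordered Phase}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a topological space $\B$ of all periodic states in the phase of Kitaev's quantum double model for a finite group $G$, and we compute all of its homotopy groups. The fundamental group is the Brauer--Picard group of $\mathrm{Vec}_G$, that is, the group of braided autoequivalences of the anyon theory. The second homotopy group is the direct sum of $\Q$ and the group of abelian anyons, the third is $\Q^2$, the fourth is $\Z$, and the rest vanish. For these phases this proves a precise form of a conjecture of Aasen, Wang and Hastings. The states are arbitrary quasi-local deformations of the model, and families need only be continuous. The answer in degrees three and higher holds for every translation invariant two-dimensional commuting projector model with local topological order.
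\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation and main result}

This paper is about the topology of a gapped phase with anyons. A family of gapped ground states parametrized by $X$ is a map from $X$ to a space of states, so the classification of families is governed by the homotopy groups of that space. For invertible phases, these spaces are the subject of a conjecture of Kitaev. Spiegel, Qi, Stephen, Hermele, Pflaum and Beaudry \cite{SQS} proved that translation invariant injective matrix product states form a $K(\Z,2)\times K(\Z,3)$, and Kubota \cite{Kub} assembled invertible lattice systems into an $\Omega$-spectrum. The first result rests on a tensor description of the states and the second on inverses under stacking.

Neither tool is available for a general state in a topologically ordered phase, and here the answer is expected to remember the anyons. Aasen, Wang and Hastings \cite[Conjecture 1]{AWH} conjectured that, apart from contributions of invertible states, the fundamental group of a two-dimensional phase is the automorphism group of its topological order, the second homotopy group is the group of abelian anyons, and only scalars remain above that. Related predictions appear in \cite{HKT,IO}. The evidence so far consists of examples. Loops and circuits that permute anyons are constructed in \cite{AWH,LVSV,LS}. Ohyama, Ando and Thorngren \cite{OAT} construct toric code families, study their nontriviality with boundary algebras, and ask what can be said beyond commuting projector Hamiltonians. To our knowledge, no \emph{upper} bound on a homotopy group of a topologically ordered phase has been proved. For instance, it was not known that a loop of toric code states which does not exchange $e$ and $m$ is contractible.

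Let $\Omega$ be the ground state of the quantum double model \cite{Kit} of a finite group $G$ on $\Z^2$. We define $\B$ to be the space of states obtained from $\Omega$, with ancillas, by periodic quasi-local evolutions. All periods are allowed. Write $\widehat G=\mathrm{Hom}(G,\mathrm U(1))$, and let $Z(G)$ be the center of $G$.

\begin{thm*}[\ref{thm:main}]
For every finite group $G$,
\[
\pi_n\B\cong\begin{cases}
\BrPic & n=1,\\
\Q\oplus Z(G)\oplus\widehat G & n=2,\\
\Q^2 & n=3,\\
\Z & n=4,\\
0 & n\geq5.
\end{cases}
\]
\end{thm*}

By \cite{ENO}, the Brauer--Picard group $\BrPic$ is the group of braided autoequivalences of the anyon theory $\Rep D(G)$. The group $Z(G)\oplus\widehat G$ is its group of abelian anyons. All other classes come from invertible states placed on the ancillas. The copies of $\Q$ are due to periodicity. They play the role of the Chern number per unit cell in \cite{SQS}, and they are rational because the cell may be enlarged. The scalars, which \cite{AWH} places in $\pi_3$, carry the topology of $\mathrm U(1)$ here and so contribute $\pi_4=\Z$.

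We do not determine the Postnikov invariants of $\B$. For models other than quantum doubles, such as general Levin--Wen models, we obtain $\pi_n\B$ only for $n\ge3$.

\subsection{Sketch of the paper}

As in \cite{SQS}, the space $\B$ is the image of a contractible space $\E$, which here consists of time-dependent interactions. Both are defined in Section~\ref{sec:space}, along with versions $\B_1$ and $\B_0$ in which the evolution is localized near a line or a point.

Section~\ref{sec:rigid} contains the main analytic tool. If a state in the phase nearly satisfies a family of commuting local constraints, then a small and canonical evolution makes it satisfy them exactly. The proof is a Newton iteration in the spirit of \cite{BHM}, performed on states instead of Hamiltonians. In Section~\ref{sec:fibration} we deduce that $\E\to\B$ is a Serre fibration.

Section~\ref{sec:defects} relates families to defects. Truncating a loop to a half-plane produces a line defect, and a defect can be pumped across the plane to produce a loop. Both constructions are due to Kitaev; see \cite{AWH,Kub}. The usual proof that the first loses no information is an Eilenberg swindle that uses stacking. We replace it by an argument that uses periodicity, and we obtain the following.

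\begin{thm*}[\ref{thm:general}]
For every translation invariant commuting projector model on $\Z^2$ with local topological order, $\pi_3\B\cong\Q^2$, $\pi_4\B\cong\Z$, and $\pi_n\B=0$ for $n\geq5$.
\end{thm*}

In Section~\ref{sec:walls} we classify line defects of the quantum double, including their quasi-local tails. Ungauging turns a defect into a spin chain with $G\times G$ symmetry, which we cut into pieces by a method adapted from \cite{KSY}; see also \cite{DFC}. The resulting labels are the ones known from exactly solvable walls \cite{BSW,KK} and from matrix product states \cite{SPC}. Section~\ref{sec:groups} proves the main theorem, and Section~\ref{sec:examples} describes generators.

\section{The Space of States}\label{sec:space}

Each site of $\Z^2$ carries a fixed finite-dimensional Hilbert space and a sequence of ancilla qubits. Any one construction uses finitely many ancillas, the same number at each site, and leaves the others in the state $|0\rangle$. So we always work in a quasi-local algebra $\fA$ with finite-dimensional sites. We use the maximum metric, with balls $B(x,r)$. We write $X^{+r}$ for the $r$-neighborhood of $X$ and $\fA(X)$ for the observables in $X$.

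\begin{defn}
A \emph{model} consists of a translation invariant family of commuting projections $P_x\in\fA(B(x,r_0))$ and a state $\Omega$ with $\Omega(P_x)=1$, such that for every box $X$ and $O\in\fA(X)$,
\begin{equation}\label{eq:lto}
P(X^{+r_0})\,O\,P(X^{+r_0})=\Omega(O)\,P(X^{+r_0}),\qquad P(Y)\coloneqq\prod_{x\in Y}P_x .
\end{equation}
The projection $P_x$ includes the projection onto $|0\rangle$ for the ancillas at $x$. We put $h_x=1-P_x$ and call the numbers $\psi(h_x)$ the \emph{violations} of a state $\psi$.
\end{defn}

Quantum double models \cite{Cui} and Levin--Wen models \cite{JNPW} satisfy \eqref{eq:lto}. It follows from \eqref{eq:lto} that $\Omega(OO')=\Omega(O)\Omega(O')$ if $O'$ is supported outside $X^{+2r_0}$, and that every state $\psi$ satisfies
\begin{equation}\label{eq:close}
\|(\psi-\Omega)|_{\fA(X)}\|\le 3\Big(\sum_{x\in X^{+r_0}}\psi(h_x)\Big)^{1/2}.
\end{equation}
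In particular $\Omega$ is the only state without violations. It is therefore pure and translation invariant.

\begin{defn}
Put $f_m(r)=m\exp(-r^{1/m})$. A \emph{generator of class $m$} is a family $F=(F_x(t))$ of self-adjoint elements of $\fA$, continuous in $t\in[0,1]$, with
\[
\|F_x(t)\|\le m,\qquad \dist\big(F_x(t),\fA(B(x,r))\big)\le f_m(r).
\]
It is \emph{localized near $Z$} if moreover $\|F_x(t)\|\le f_m(\dist(x,Z))$. It defines automorphisms $\alpha^F_t$ by $\alpha_0^F=\mathrm{id}$ and $\frac d{dt}\alpha^F_t(O)=i\sum_x[F_x(t),\alpha^F_t(O)]$. For a state $\psi$ we write $\psi F=\psi\circ\alpha^F_1$.

An automorphism $\alpha$ is \emph{$m$-local} if $\dist(\alpha^{\pm1}(O),\fA(X^{+r}))\le|X|f_m(r)\|O\|$ for all finite $X$, all $O\in\fA(X)$ and all $r$.
\end{defn}

We use two standard consequences of the Lieb--Robinson bound \cite{NSY}. For each $m$ there is an $m'$, independent of the dimensions of the sites, such that if $F,F'$ have class $m$, then $\alpha^F_t$ is $m'$-local and, for $O\in\fA(X)$,
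\begin{equation}\label{eq:duhamel}
\|\alpha^F_t(O)-\alpha^{F'}_t(O)\|\le\|O\|\sum_{y\in X}\sum_x f_{m'}(|x-y|)\sup_s\|F_x(s)-F'_x(s)\|^{1/2}.
\end{equation}
Hence generators form a group under
\[
(FF')_x(t)=F_x(t)+\alpha^F_t(F'_x(t)),\qquad \alpha_t^{FF'}=\alpha_t^F\circ\alpha_t^{F'},
\]
with identity element $0$. The class of a product or inverse is bounded in terms of the classes of the factors. The generators localized near $Z$ form a normal subgroup, and $F\equiv F'$ modulo this subgroup exactly when $F-F'$ is localized near $Z$.

\begin{defn}
Let $Z_2=\Z^2$, $Z_1=\{0\}\times\Z$ and $Z_0=\{0\}$. Let $\E_j(m)$ be the set of generators of class $m$ that use at most $m$ ancillas, are localized near $Z_j$, and have period $m!$ along $Z_j$. We give it the norm $\sup_{x,t}\|F_x(t)\|$. Let $\B_j(m)=\{\Omega F:F\in\E_j(m)\}$, with the weak* topology. Define
\[
\E_j=\operatorname*{colim}_m\E_j(m),\qquad \B_j=\operatorname*{colim}_m\B_j(m),\qquad \cS_j=\{F\in\E_j:\Omega F=\Omega\},
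\]
and $p\colon\E_j\to\B_j$ by $p(F)=\Omega F$. We write $\E=\E_2$ and $\B=\B_2$. The base points are $0$ and $\Omega$.
\end{defn}

A continuous map from a compact space into one of these colimits is the same as a continuous map into some stage. We call such a map a \emph{family}. The group operations preserve families, and $\E_j$ is contractible by scaling.

\begin{rem}
Each state $\Omega F$ is a gapped ground state of $\sum_x(\alpha_1^F)^{-1}(h_x)$. Conversely, along a smooth gapped path of finite-range Hamiltonians, the ground state is transported by a generator \cite{BMNS,MO}, which is periodic if the Hamiltonians are. This is why $\B$ represents the phase of $\Omega$. The proofs do not use this remark.
\end{rem}

\begin{rem}\label{rem:coarse}
We often \emph{coarse-grain}, regarding $N\times N$ cells as sites. A model remains a model with the same $r_0\ge1$. An $m$-local automorphism becomes $m_1$-local with $m_1$ independent of $N$, because $(rN)^{1/m}\ge r^{1/m}+N^{1/m}-1$ for $r\geq1$. A bound $\psi(h_x)\le f_m(\dist(x,Z))$ passes to cells in the same way.
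\end{rem}

\section{Local Rigidity}\label{sec:rigid}

In this section the lattice is $\Z$ or $\Z^2$. We also allow a finite group to act on-site. In that case $\fA$ denotes the invariant observables, automorphisms commute with the group, and \eqref{eq:lto} is required only for invariant $O$. Besides the model, fix \emph{any} family of commuting projections $Q_x\in\fA(B(x,r_0))$, put $q_x=1-Q_x$, and fix a set of sites $Z$.

\begin{thm}\label{thm:rigid}
There are $\delta>0$ and $m'$, depending only on $m$ and $r_0$, with the following property. Suppose $\psi=\Omega\circ\alpha$ with $\alpha$ $m$-local, and
\[
\psi(q_x)\le\min\{\delta,\ f_m(\dist(x,Z))\}\quad\text{for all }x.
\]
Then there is a generator $K(\psi)$ of class $m'$, localized near $Z$, such that $(\psi K(\psi))(q_x)=0$ for all $x$. Moreover:
\begin{enumerate}[\rm(i)]
\item $K(\psi)$ depends on $\psi$ and not on $\alpha$. It is invariant under all translations that preserve $\psi$, $Z$ and $(Q_x)$.
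\item $K(\psi)\to0$ uniformly as $\sup_x\psi(q_x)\to0$, and $K(\psi)=0$ if all $\psi(q_x)$ vanish.
\item If $Z=Z_j$ and $Q=P$, then $K$ is weak*-continuous on states with a given period along $Z_j$.
\end{enumerate}
\end{thm}

\begin{proof}
Constants $C$ depend only on $r_0$.

\emph{One step.} Let $r\ge2r_0$ and $0<\eta<1$. Suppose that $\psi(q_x)\le\eta^2$ for all $x$, and that
\begin{equation}\label{eq:spread}
\dist(\alpha^{\pm1}(O),\fA(X^{+r}))\le\eta^4\|O\|\quad\text{for boxes $X$ of side at most $20r$ and }O\in\fA(X).
\end{equation}
Let $\Psi$ be the GNS vector of $\psi$. Since $\Omega$ factorizes over distant regions,
\begin{equation}\label{eq:pair}
\psi(q_yq_z)\le C\eta^4\quad\text{if }|y-z|>4r.
\end{equation}
Order the sites lexicographically and define projections
\[
O_y=q_y\prod_{z<y,\ |z-y|\le4r}Q_z\ \in\fA(B(y,5r)).
\]
The projection $R=\alpha^{-1}(P(B(y,7r)))$ fixes $\Psi$. By \eqref{eq:lto} and \eqref{eq:spread}, $\|RO_yR-\psi(O_y)R\|\le2\eta^4$. Hence $\|O_yR\|\le C\eta$ and $\|[R,O_y]\Psi+O_y\Psi\|\le C\eta^2$. Replacing $R$ by a self-adjoint local approximation gives an anti-self-adjoint $T\in\fA(B(y,9r))$ for which
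\[
J_y(T)\coloneqq\|(T+O_y)\Psi\|^2+\eta^2\big(\|T\|^2+\|T\|_2^2\big)\le C\eta^4 .
\]
Here $\|\cdot\|_2$ is the normalized Hilbert--Schmidt norm. Let $K_y$ be the unique minimizer of the strictly convex function $J_y$ among anti-self-adjoint elements of $\fA(B(y,9r))$. It depends only on a local restriction of $\psi$, and it does so continuously. Comparison with $T$ and with $0$ gives
\begin{equation}\label{eq:Ky}
\|K_y\|\le C\eta,\qquad\|(K_y+O_y)\Psi\|\le C\eta^2,\qquad\|K_y\|\le\psi(q_y)^{1/2}/\eta .
\end{equation}
At sites with $\psi(q_y)\le\eta^4$, these bounds also hold with $K_y=0$.

Let $\beta=\exp(-\sum_y\operatorname{ad}K_y)$ and $B=B(x,10r)$. By Taylor's formula,
\[
\Big\|\beta(q_x)-q_x-\sum_{y\in B}[q_x,K_y]\Big\|\le Cr^4\eta^2 .
\]
By \eqref{eq:Ky}, $[q_x,K_y]\Psi$ is within $C\eta^2$ of $-q_xO_y\Psi$. The projections $O'_y=q_y\prod_{z\in B,\,z<y}Q_z$ sum over $y\in B$ to $1-\prod_{z\in B}Q_z$, so $q_x\sum_{y\in B}O_y'=q_x$. As all these projections commute,
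\[
q_x|O_y-O'_y|\le\sum_{z\in B,\ |z-y|>4r}q_yq_z+\sum_{z\notin B,\ |z-y|\le4r}q_xq_z .
\]
So \eqref{eq:pair} gives $\|q_x(O_y-O'_y)\Psi\|\le Cr\eta^2$. Altogether,
\begin{equation}\label{eq:quad}
\psi(\beta(q_x))^{1/2}=\|\beta(q_x)\Psi\|\le Cr^4\eta^2 .
\end{equation}

\emph{Iteration.} Choose an integer $M\ge600$ so large that $\theta=\log(3/2)/\log M<1/m$. For a large even integer $r$, depending on $m$ and $r_0$, put
\[
s_k=M^kr,\qquad\eta_k=\exp(-s_k^\theta),\qquad\delta=\eta_0^2 .
\]
Then $\eta_{k+1}=\eta_k^{3/2}$. At step $k$ we apply the construction, with parameters $(s_k,\eta_k)$, to $\psi_k=\psi\circ\gamma_k$, where $\gamma_k=\beta_0\circ\dots\circ\beta_{k-1}$. We set $K^{(k)}_y=0$ when $\dist(y,Z)>s_k$. Three things must be checked.

First, the bound $\psi_k(q_x)\le\eta_k^2$ propagates by \eqref{eq:quad}, since $Cs_k^4\eta_k^2\le\eta_{k+1}$.

Second, $\gamma_k$ acts only within distance $10s_{k-1}$ of $Z$. So $\psi_k(q_y)=\psi(q_y)\le f_m(s_k)\le\eta_k^4$ at the sites that we discard.

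Third, put $\mu=s_{k-1}^{\theta-1}/40$. For $i<k$ we have $18\mu s_i\le s_i^\theta/2$, so $\sum_{i<k}Cs_i^4\eta_ie^{18\mu s_i}\le1$. The Lieb--Robinson bound with weight $e^{\mu\operatorname{diam}}$ \cite{HK} then gives
\[
\dist\big(\gamma_k^{\pm1}(O),\fA(X^{+s_k/2})\big)\le C|X|e^{-\mu s_k/2}\|O\|\le C|X|\eta_k^5\|O\|,
\]
because $\mu s_k/2=Ms_k^\theta/120$. As $\alpha$ is $m$-local and $\theta<1/m$, the automorphism $\alpha\circ\gamma_k$ satisfies \eqref{eq:spread} with parameters $(s_k,\eta_k)$. For $k=0$ the last two points follow directly from the hypotheses.

Let $K(\psi)$ generate $\beta_k$ during the time interval $[2^{-k-1},2^{-k}]$, using a fixed bump function. Its terms on that interval have norm at most $C2^k\eta_k$ and radius $9s_k$, and they are centered within $s_k$ of $Z$. So $K(\psi)$ has the required class and localization, and $\psi K(\psi)=\lim\psi_k$ annihilates every $q_x$. Property (i) is clear. Properties (ii) and (iii) hold for each $K^{(k)}$ by induction, using the last bound of \eqref{eq:Ky} for (ii). They pass to $K(\psi)$ because $2^k\eta_k\to0$.
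\end{proof}

\section{The Fibration \texorpdfstring{$\E\to\B$}{E to B}}\label{sec:fibration}

Let $\cD_j(m)$ be the set of states $\psi=\Omega F$ with $\psi(h_x)\le f_m(\dist(x,Z_j))$, where $F$ has class $m$, uses at most $m$ ancillas and has period $m!$ along $Z_j$. We do not require $F$ to be localized. We call elements of $\cD_j=\bigcup_m\cD_j(m)$ \emph{defects} along $Z_j$. The group $\E_j$ acts on $\cD_j$, and $\B_j$ is the orbit of $\Omega$.

\begin{prop}\label{prop:lift}
For every weak*-continuous map $u\mapsto\psi_u$ from $[0,1]^n$ to $\cD_j(m)$, there is a family $F_u$ in $\E_j$ with $\psi_u=\psi_0F_u$. Consequently $p\colon\E_j\to\B_j$ is a Serre fibration, and $\pi_{k+1}\B_j\cong\pi_k\cS_j$ for $k\ge0$.
\end{prop}

\begin{proof}
Fix $v$ and write $\psi_v=\Omega F$. The violations of $\psi_uF^{-1}$ are the values of $\psi_u-\psi_v$ on $(\alpha_1^F)^{-1}(h_x)$. They decay away from $Z_j$ by \eqref{eq:close}. By periodicity they are uniformly small for $u$ near $v$. Theorem~\ref{thm:rigid} with $Q=P$ gives a continuous $K_u\in\E_j$ with $\psi_uF^{-1}K_u=\Omega$. Thus $\psi_u=\psi_vF'_u$ near $v$, where $F'_u=F^{-1}K_u^{-1}F\in\E_j$.

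Subdivide the cube so that each small cube has such a family $F'$, and add the small cubes in lexicographic order. Each new cube has a retraction $r$ onto its intersection with the previous ones. Extend $F$ over it by $F_u=F_{r(u)}(F'_{r(u)})^{-1}F'_u$.

Finally, apply this to a homotopy $\psi_{u,s}$ in $\B_j$. A lift $\tilde F_u$ at $s=0$ extends as $\tilde F_uF_{u,0}^{-1}F_{u,s}$.
\end{proof}

We will repeatedly use the following \emph{correction}. Let $F_u$ be a family in $\E_j$ such that the states $\Omega F_u$ satisfy the hypotheses of Theorem~\ref{thm:rigid} with $Q=P$, possibly after coarse-graining. Then
\[
F_u^\natural\coloneqq F_u\,K(\Omega F_u)
\]
is a family in $\cS_j$, and $F_u^\natural=F_u$ whenever $F_u\in\cS_j$. The threshold $\delta$ does not depend on the period. In particular, two based families in $\cS_j$ of class $m$ are homotopic if their distance is small in terms of $m$: correct the linear path between them.

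Call $F\in\E_j$ \emph{confined} if, for some $R$, all its terms lie in $\fA(Z_j^{+R})$ and $F_x=0$ for $x\notin Z_j^{+R}$. For a family we require a single $R$. Let $\cH$ be the GNS space of $\Omega$, including all ancillas.

\begin{lem}\label{lem:point}
\leavevmode
\begin{enumerate}[\rm(i)]
\item We have $\pi_1\cS_0\cong\Z$, generated by a family acting on one ancilla, and $\pi_k\cS_0=0$ for $k\ne1$.
\item A defect $\psi\in\cD_0$ lies in $\B_0$ if and only if it is a vector state of $\cH$.
\item A confined element of $\cS_0$ is joined to $0$ by a confined path in $\cS_0$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $V_X=\fA(X)\Omega\subset\cH$. For $O\in\fA(X)$, condition \eqref{eq:lto} says that $OP(X^{+r_0})$ is $\|O\Omega\|$ times a partial isometry. So every unit vector of $V_X$ is obtained from $\Omega$ by a unitary on $X^{+2r_0}$. If the vector is orthogonal to $\Omega$ and $w$ is the corresponding partial isometry, then $\exp t(w-w^*)$ rotates $\Omega$ towards it. Elements of $\E_0$ integrate continuously to unitaries in $\fA$. By Proposition~\ref{prop:lift} we therefore have maps on families
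\[
\C\bP^\infty=\bigcup_X\bP(V_X)\longrightarrow\B_0\longrightarrow\bP(\cH).
\]
The composite is a weak equivalence, so the first map is injective on homotopy groups.

For surjectivity, truncate a based family $\sigma$ in $\cS_0$ to a box $X$ of size $w$. The resulting states lie in $\bP(V_X)$, and their distance from $\Omega$ is stretched exponentially small in $w$. Rotating them back to $\Omega$ gives a confined family in $\cS_0$. Its class is bounded independently of $w$, and it converges to $\sigma$. So it is homotopic to $\sigma$ for large $w$. This proves (i).

For (ii), suppose $\psi$ is a vector state. Choose a local unitary $u$ with $\|\psi\circ\Ad u-\Omega\|$ small, coarse-grain so that $u$ is supported in the cells next to the origin, and apply Theorem~\ref{thm:rigid}. By Remark~\ref{rem:coarse}, the required smallness does not depend on $u$. The converse is clear.

For (iii), let $X$ be a box containing the support and at least one ancilla, and let $s\neq1$ be the support projection of $\Omega$ on $X$. The unitaries on $X$ that fix $\Omega$ up to phase form the group $\mathrm U(1)\times\mathrm U(\ker s)$. It is connected and surjects onto $\pi_1$ of the full unitary group. Hence the space of paths from $1$ to this subgroup is connected.
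\end{proof}

\section{Families and Defects}\label{sec:defects}

Fix $j\in\{1,2\}$. Let $\tau$ be the unit translation along $Z_j$ and transverse to $Z_{j-1}$. It is horizontal for $j=2$ and vertical for $j=1$. For $F\in\E_j$, let $F^+$ be obtained by discarding the terms $F_x$ whose coordinate in this direction is negative. By \eqref{eq:duhamel}, $(FF')^+\equiv F^+F'^+$ modulo $\E_{j-1}$, and $\Omega\sigma^+\in\cD_{j-1}$ for $\sigma\in\cS_j$. Define
\[
\cR_j=\{(\sigma,\beta)\in\cS_j\times\E_{j-1}:\Omega\sigma^+\beta=\Omega\}.
\]
We identify an element of $\cR_j$ with the generator $\rho=\sigma^+\beta$, which determines $\sigma$. By Proposition~\ref{prop:lift}, applied to the defects $\Omega\sigma^+$, the map $\cR_j\to\cS_j$ is a Serre fibration with fiber $\cS_{j-1}$. We obtain an exact sequence
\begin{equation}\label{eq:les}
\pi_k\cS_{j-1}\longrightarrow\pi_k\cR_j\longrightarrow\pi_k\cS_j\xrightarrow{\ \partial\ }\pi_{k-1}\cS_{j-1}\qquad(k\ge1).
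\end{equation}
If $L$ is a multiple of the period of $\sigma$, then
\[
D_L(\rho)\coloneqq\rho\,(\tau^L\rho)^{-1}\in\cS_{j-1},\qquad D_{nL}=D_L\cdot\tau^LD_L\cdots\tau^{(n-1)L}D_L .
\]

\begin{lem}\label{lem:key}
Let $\rho$ be a based map $S^k\to\cR_j$, with $k\ge0$, and let $\sigma$ be its image in $\cS_j$. If $D_L(\rho)$ is null-homotopic in $\cS_{j-1}$, then $\sigma$ is null-homotopic in $\cS_j$.
\end{lem}

\begin{proof}
Put $\rho_i=\tau^{iL}\rho$, and let $D^s$ be a null-homotopy of $D_L(\rho)$. Then $(\tau^{iL}D^s)\rho_{i+1}$ deforms $\rho_i$ to $\rho_{i+1}$ through generators that fix $\Omega$, and its class does not depend on $i$. Moving one end at a time, we obtain null-homotopies of
\[
a=\rho_0\rho_N^{-1}\qquad\text{and}\qquad a'=\rho_{2N}^{-1}\rho_N .
\]
They consist of generators that fix $\Omega$ and are localized near the parts of $Z_j$ with transverse coordinate in $[0,NL]$ and $[NL,2NL]$, respectively. Their class is independent of $N$.

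For such a generator $b$, put $\Per(b)=\sum_{n\in\Z}\tau^{2nNL}b\in\E_j$. Its class is bounded independently of $N$. Consecutive slabs are a distance $NL$ apart, so by \eqref{eq:duhamel} the violations of $\Omega\Per(b)$ tend to zero as $N\to\infty$. Correcting the two null-homotopies shows that $\Per(a)^\natural$ and $\Per(a')^\natural$ are null-homotopic for large $N$.

We now compare their product with $\sigma$, up to errors that tend to zero as $N\to\infty$. Within distance $NL/2$ of the coordinate $0$, the generators $\Per(a)$ and $\Per(a')$ agree with $\rho_0$ and $\rho_0^{-1}\sigma$. Within distance $NL/2$ of the coordinate $NL$, they agree with $\sigma\rho_N^{-1}$ and $\rho_N$. In both cases the product is $\sigma$. By Theorem~\ref{thm:rigid}(ii), the families $\Per(a)^\natural\Per(a')^\natural$ converge to $\sigma$, and they have bounded class. So they are eventually homotopic to $\sigma$.
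\end{proof}

\begin{prop}\label{prop:drift}
\leavevmode
\begin{enumerate}[\rm(i)]
\item Let $k\ge1$, and suppose that $\tau$ acts trivially on $\pi_k\cS_{j-1}$. Then $d[\sigma]=[D_L(\rho)]\otimes\frac1L$ defines an injective homomorphism from $\ker\partial\subset\pi_k\cS_j$ to $\pi_k\cS_{j-1}\otimes\Q$.
\item Suppose that $\pi_0\cS_{j-1}$ is finite. Then $\sigma\in\cS_j$ lies in the identity component if and only if $\Omega\sigma^+\in\B_{j-1}$.
\end{enumerate}
\end{prop}

\begin{proof}
In (i) we have $[D_{nL}]=n[D_L]$. So $d$ is a well-defined homomorphism on $\pi_k\cR_j$. It vanishes on $\pi_k\cS_{j-1}$, and by \eqref{eq:les} it descends to $\ker\partial$. If $d[\sigma]=0$, then $[D_{nL}]=0$ for some $n$, and Lemma~\ref{lem:key} applies.

In (ii), the ``only if'' part is Proposition~\ref{prop:lift}. Conversely, lift $\sigma$ to $\rho\in\cR_j$ and choose $L$ so that $\tau^L$ acts trivially on $\pi_0\cS_{j-1}$. Then $[D_{nL}]=[D_L]^n$ is trivial for some $n$, and Lemma~\ref{lem:key} applies again.
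\end{proof}

The next lemma is a version of Kitaev's pump.

\begin{lem}\label{lem:pump}
Let $b\colon S^k\to\cS_{j-1}$ be a confined based family that is homotopic to $\tau b$ through confined families. Then $[b]$ lies in the image of $\partial$. In the setting of Proposition~\ref{prop:drift}{\rm(i)}, the image of $d$ contains $[b]\otimes\frac1L$ for all large $L$.

The hypothesis holds if $b$ is confined and acts only on ancillas. In that case the preimages can be chosen to have the same two properties.
\end{lem}

\begin{proof}
For large $L$, the translates $b_n=\tau^{nL}b$ have disjoint supports. Then $\sigma=\sum_nb_n$ has the lift $\rho=\sum_{n\ge0}b_n$, and $D_L(\rho)=b$.

Concatenating translates of the given homotopy yields a path $c^s$ from $0$ to $b_0^{-1}b_1$, supported between the coordinates $-R$ and $L+R$, with $R$ independent of $L$. Put
\[
C^s=\sum_n\tau^{2nL}c^s,\qquad C'^s=\sum_n\tau^{(2n+1)L}(c^s)^{-1}.
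\]
Then $C^1=C'^1$, so $C^s(C'^s)^{-1}$ is a based $(k+1)$-sphere in $\cS_j$. Restricting both sums to $n\ge0$ gives a lift to $\cR_j$ that ends at $b^{-1}$. Hence $[b]$ is in the image of $\partial$.

Now suppose $b$ acts only on ancillas. On each line in the direction of $\tau$, take a segment that extends one site beyond the support of $b$. The cyclic shift of its ancillas is joined to $1$ by unitaries fixing $|0\cdots0\rangle$. Conjugating the terms of $b$ by these unitaries deforms $b$ to $\tau b$, up to the labelling of its terms by sites. A relabelling is a linear homotopy that does not change the automorphisms.
\end{proof}

\begin{thm}\label{thm:general}
For every model, $\pi_3\B\cong\Q^2$, $\pi_4\B\cong\Z$, and $\pi_n\B=0$ for $n\ge5$. There is also an exact sequence
\begin{equation}\label{eq:pi2}
0\longrightarrow\Q\longrightarrow\pi_2\B\xrightarrow{\ \partial\ }\pi_0\cS_1 .
\end{equation}
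\end{thm}

\begin{proof}
Let $j\in\{1,2\}$ and $k\ge1$. Suppose that all classes in $\pi_k\cS_{j-1}$ and $\pi_{k-1}\cS_{j-1}$ have confined representatives acting only on ancillas. Proposition~\ref{prop:drift} and Lemma~\ref{lem:pump} then give an exact sequence
\[
0\longrightarrow\pi_k\cS_{j-1}\otimes\Q\longrightarrow\pi_k\cS_j\longrightarrow\pi_{k-1}\cS_{j-1}\longrightarrow0,
\]
and all classes in the middle group have such representatives too. By Lemma~\ref{lem:point} this applies to $j=1$ and all $k\geq1$. It gives $\pi_1\cS_1\cong\Q$, $\pi_2\cS_1\cong\Z$, and $\pi_k\cS_1=0$ for $k\geq3$. It therefore applies to $j=2$ and $k\geq2$. So $\pi_2\cS_2$ is an extension of $\Q$ by $\Q$, $\pi_3\cS_2\cong\Z$, and the higher groups vanish. For $j=2$ and $k=1$, the same results identify $\ker\partial$ with $\Q$. Now use Proposition~\ref{prop:lift}.
\end{proof}

\section{Line Defects of the Quantum Double}\label{sec:walls}

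From now on the model is the quantum double of $G$. Each edge carries $\C G$ and is oriented to the right or upwards. A site owns the two edges leaving it. The gauge transformation $U_v(g)$ multiplies the outgoing edges at $v$ by $g$ on the left and the incoming edges by $g^{-1}$ on the right. The constraints are $A_v=|G|^{-1}\sum_gU_v(g)$, the projections $B_p$ onto trivial holonomy around plaquettes, and the ancilla constraints.

\subsection{Gauging}

A \emph{column} is a vertical line of the lattice. The \emph{strip} $(a,b)$ consists of the edges strictly between the columns $a$ and $b$, together with the ancillas of the sites with first coordinate in $[a,b)$. We regard it as a spin chain whose sites are its rows. Constant gauge transformations on the two columns give an on-site action of $\Gamma=G\times G$. If $b-a\ge2$, each row is a multiple of the regular representation of $\Gamma$. With enough ancillas, a row therefore contains any given representation.

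We use the gauging map of \cite{HVSCV}. For a set $C$ of columns, let $\fA_C$ be the algebra of everything except the vertical edges of $C$. Let $|1\rangle$ be the configuration in which these edges equal $1\in G$. For a local observable $O$, define
\[
\fE_C(O)=|G|^{|\Lambda|}\,\langle1|A_\Lambda OA_\Lambda|1\rangle\in\fA_C,\qquad A_\Lambda=\prod_{v\in\Lambda}A_v .
\]
Here $\Lambda$ is a union of finite intervals, at most one on each column of $C$, containing every vertex of $C$ adjacent to the support of $O$. Adding a vertex $v$ at the end of an interval changes nothing, since only $U_v(1)$ leaves the outermost edge equal to $1$. So $\fE_C$ is a well-defined unital completely positive map. We call $\varphi\circ\fE_C$ the \emph{gauging} of a state $\varphi$. It satisfies the constraints $A_v$ on $C$.

Columns can be gauged in any order, and $\fE_C$ enlarges supports by at most one lattice step. If $\varphi,\varphi'$ are chains on adjacent strips, we write $\varphi*\varphi'$ for the chain obtained by gauging their common column.

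Let $O\in\fA_C$ be local and invariant under the constant gauge transformations of each column in $C$. There is a unique gauge invariant operator $\hat O$ that is diagonal in the vertical edges of $C$ between the rows of $O$, acts trivially on the other edges of $C$, and equals $O$ on $|1\rangle$. The map $O\mapsto\hat O$ is a $*$-homomorphism, and $\fE_C(\hat OY\hat O')=O\,\fE_C(Y)\,O'$. Thus an invariant generator $F$ on a strip gives a confined generator $\hat F$, and gauging intertwines their actions on states.

On a strip of width one, let $\iota$ be the uniform mixture over $g\in G$ of the product states in which all edges equal $g$ and all ancillas are in $|0\rangle$. On wider strips we write $\iota$ for $\iota*\dots*\iota$. The gauging of $\iota$ on all strips has no violations, so it is $\Omega$. For an invariant state $\varphi$ on $(a,b)$, let $\Omega[\varphi]$ be the gauging of $\varphi$ surrounded by copies of $\iota$. The \emph{outer constraints} of $(a,b)$ are the $A_v$ on or outside the two columns, together with the plaquette and ancilla constraints outside the strip.

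\begin{lem}\label{lem:ungauge}
The map $\varphi\mapsto\Omega[\varphi]$ is an affine bijection from invariant states of the strip onto states satisfying the outer constraints.
\end{lem}

\begin{proof}
The states $\Omega[\varphi]$ satisfy these constraints, and $\Omega[\varphi](\hat O)=\varphi(O)$ shows injectivity.

Let $\omega$ satisfy the outer constraints, and let $C$ consist of all columns outside the open interval $(a,b)$. Let $E$ be the projection onto the value $1$ on the vertical edges meeting $\Lambda$. By gauge invariance, $\varphi'(Y)=\omega(EY)/\omega(E)$ is independent of $\Lambda$ for large $\Lambda$. It defines a state on $\fA_C$ that is invariant under the constant gauge transformations of each column.

The edges meeting $\Lambda$ form vertical paths. Let $\Pi_{\mathbf g}$ be the projection onto holonomies $\mathbf g$ along them. Then $A_\Lambda EA_\Lambda=|G|^{-|\Lambda|}A_\Lambda\Pi_{\mathbf 1}$, and gauge invariance at the ends of the paths gives
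\[
\varphi'(\fE_C(O))=\sum_{\mathbf g}\omega(\Pi_{\mathbf g}O\Pi_{\mathbf g}).
\]
By flatness, each holonomy can be measured on $\omega$ along a path that goes around the support of $O$, away from the strip. So the sum equals $\omega(O)$.

Flatness also forces the horizontal edges between two neighboring columns of $C$ outside the strip to have a common value in $\varphi'$. Invariance on the columns other than $a,b$ makes these values uniform, independent of each other, and independent of the strip. Hence $\varphi'$ is the product of a state on the strip with copies of $\iota$.
\end{proof}

\subsection{Fixed point chains}

A \emph{$\Gamma$-algebra} is a finite-dimensional $C^*$-algebra $M$ with an action of $\Gamma$. Write $M\sim M'$ if $\Rep M$ and $\Rep M'$ are equivalent as categories with $\Gamma$-action. Call $M$ \emph{transitive} if $\Gamma$ permutes its simple summands transitively. In that case $M=\Ind_H^\Gamma\End(W)$ for a subgroup $H$ and a projective representation $W$, with class $\mu\in H^2(H;\mathrm U(1))$. Define
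\[
M*M'=(M\otimes M')\rtimes G,
\]
where $G$ acts through the second factor of $\Gamma$ on $M$ and through the first on $M'$. The remaining factors make $M*M'$ a $\Gamma$-algebra.

We use the following algebraic facts \cite{Os,ENO}. Every finite semisimple $\mathrm{Vec}_G$-bimodule category has the form $\Rep M$. The indecomposable ones correspond to transitive $M$, and they are classified by the conjugacy class of $(H,\mu)$. The relative tensor product is the equivariantization for the middle action of $G$, so it corresponds to $*$. The unit is the function algebra $C(G)$. Thus $\BrPic$ is the group of $\sim$-classes that are invertible under $*$. We also note that
\begin{equation}\label{eq:unit}
M*C(G)\cong M\otimes\End(\C G)\cong C(G)*M,
\end{equation}
where $\Gamma$ acts on $\End(\C G)$ through a linear representation.

Let $L^2(M)$ be $M$ with the inner product given by the trace of the regular representation. Multiplication $m_n\colon L^2(M)^{\otimes n}\to L^2(M)$ is then a coisometry. Let $\varphi_M$ be the state of the chain with sites $L^2(M)$ whose density matrix on $n$ consecutive sites is $m_n^*m_n/\dim M$. If $M=\bigoplus_i\End(W_i)$, the sites are $\bigoplus_iW_i\otimes\overline W_i$. The state $\varphi_M$ is a mixture over $i$ of products of maximally entangled bonds $\xi_i\in\overline W_i\otimes W_i$.

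The \emph{bond constraints} $m_2^*m_2$ commute with one another. If $M$ is transitive, $\varphi_M$ is their only invariant solution, and \eqref{eq:lto} holds for invariant observables. A \emph{realization} of $\varphi_M$ in a strip is its image under an equivariant isometry from $L^2(M)$ into a block of rows, repeated periodically starting at row $0$. Unless stated otherwise, a block is a single row. For example, $\iota$ is a realization of $\varphi_{C(G)}$ in a strip of width one.

\begin{lem}\label{lem:star}
We have $\varphi_M*\varphi_{M'}=\varphi_{M*M'}$.
\end{lem}

\begin{proof}
Put $N=M*M'$. Identify a row, with matter $x\in M\otimes M'$ and vertical edge $g$, with $xu_g\in L^2(N)$. Consider the rows $1,\dots,n$. Multiplication in $N$ is invariant under gauge transformations at the vertices $2,\dots,n$. When all edges equal $1$, it reduces to multiplication in $M\otimes M'$. Therefore the projections $A_v$ at these vertices send the reference state to the normalized projection onto $m_n^*(L^2(M\otimes M')u_1)$.

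The two remaining vertices $1$ and $n+1$ each touch an edge that is traced out. So they act by averaging over left and right multiplication by the $u_g$. The result is the normalized projection onto $m_n^*L^2(N)$.
\end{proof}

\begin{lem}\label{lem:compare}
Let $M\sim M'$ be transitive. In a strip of width at least two, any realizations of $\varphi_M$ and $\varphi_{M'}$, with blocks of any lengths, are related by a periodic invariant generator.
\end{lem}

\begin{proof}
Write $M=\Ind_H^\Gamma\End(W)$ and $M'=\Ind_H^\Gamma\End(W')$, where $W$ and $W'$ have the same cocycle. For $V,V'\in\{W,W'\}$, the space $E(V,V')=\Ind_H^\Gamma(V\otimes\overline{V'})$ is a linear representation. Consider a run of such sites with equal labels in $\Gamma/H$ and maximally entangled bonds. It is supported on a copy of $E(V,V')$, where $V,V'$ are its outer bond spaces.

Cut the chain at common block boundaries into pieces of equal length. On three consecutive pieces, $\varphi_M$ is supported on a copy of $E(W,W)$. A second copy is given by the run
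\[
E(W,W'),\quad E(W',W'),\quad E(W',W),
\]
where the middle site is embedded as for $\varphi_{M'}$ and the outer sites are embedded in any equivariant way. An equivariant isometry between subrepresentations extends to an invariant unitary, so one invariant gate carries the first copy to the second. Apply this gate with a period of four pieces.

Between two middle sites, the new state is supported on a copy of $E(W',W')$. A second layer of invariant gates carries this copy to the one belonging to $\varphi_{M'}$. Invariant unitaries have invariant logarithms, so the two layers come from a generator.
\end{proof}

Write $\omega\approx\omega'$ if $\omega'\in\omega\E_1$. Widening a strip replaces $\varphi_M$ by $\iota*\varphi_M*\iota$. So, for transitive $M$, the $\approx$-class of $\Omega[\varphi_M]$ depends only on the $\sim$-class of $M$.

\subsection{Classification of line defects}

\begin{prop}\label{prop:normal}
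For every $\omega\in\cD_1$ there is a transitive $M$ with $\omega\approx\Omega[\varphi_M]$.
\end{prop}

\begin{proof}
\emph{Step 1: reduction to a chain.} The state $\omega$ nearly satisfies the outer constraints of a wide strip. By Theorem~\ref{thm:rigid} we may assume that it satisfies them exactly. Then $\omega=\Omega[\varphi]$ for a periodic invariant state $\varphi$. Since $\omega$ is pure, $\varphi$ is pure on the invariant observables. So $\varphi$ is the $\Gamma$-average of a pure extension $\varphi_1$.

Translation permutes the finitely many factor components of $\varphi$, so each of them is periodic. Each is given by a finite rank density matrix in an irreducible representation, and this matrix commutes with the unitary implementing the translation. So each component is a mixture of equivalent periodic pure states. Such states agree at infinity and hence coincide. Thus the orbit of $\varphi_1$ consists of pairwise inequivalent periodic pure states. Let $H$ be the stabilizer of $\varphi_1$.

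\emph{Step 2: $\varphi_1$ is split.} Let $\fA_\pm$ be the algebras of the rows with $\pm y\ge n$. Write $\omega=\Omega F$. By \eqref{eq:duhamel}, on these two half-strips and their boundary columns, $\alpha_1^F$ is within $o(1)$ of an automorphism generated separately in the half-planes $\pm y\geq n/2$. The state $\Omega$ factorizes between these half-planes. So on $\fA_-^\Gamma\otimes\fA_+^\Gamma$, the state $\varphi$ is within $o(1)$ in norm of the product $\varphi_-\otimes\varphi_+$ of its restrictions.

Equivalently, the $\Gamma\times\Gamma$-average $\bar\varphi$ of $\varphi$ on $\fA_-\otimes\fA_+$ is within $o(1)$ of $\varphi_-\otimes\varphi_+$. On this algebra $\varphi_1$ is a type I factor state, and $\varphi_1\le|\Gamma|^2\bar\varphi$. For large $n$ it is therefore not disjoint from $\varphi_-\otimes\varphi_+$, which is a finite mixture of products of factor states. Hence it is quasi-equivalent to one of these products.

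It follows that the GNS space of $\varphi_1$ is $\cH_-\otimes\cH_+$, with the two half-chains acting irreducibly on the factors. The group $H$ fixes the GNS vector $\Psi$ and acts on the factors by projective representations with opposite cocycles.

\emph{Step 3: one cut.} Let $W\subset\cH_+$ be an irreducible subrepresentation in the Schmidt support of $\Psi$. Then there are $H$-invariant unit vectors $\Psi_-\in\cH_-\otimes W$ and $\Psi_+\in\overline W\otimes\cH_+$. Put $M=\Ind_H^\Gamma\End(W)$. On each side of the cut, add a copy of $L^2(M)$ in the invariant state $\kappa$ proportional to $1\in M$. This can be done with ordinary ancillas, because a row tensored with any representation is again a multiple of the regular representation.

The unit vectors
\[
\Psi\otimes\kappa\otimes\kappa\qquad\text{and}\qquad\Psi'=\Psi_-\otimes\xi\otimes\Psi_+
\]
are both $H$-invariant. Here $\Psi'$ lies in the summand $W\otimes\overline W$ of both new sites, and $\xi$ is the bond between them. So $e^{iT}$ maps the first vector to the second for some bounded $H$-invariant self-adjoint $T$. The components of $\varphi$ are inequivalent, so the $\Gamma$-translates of $T$ form an invariant element of the von Neumann algebra of $\varphi\otimes\kappa\otimes\kappa$. By Kaplansky's density theorem and averaging, for each $\varepsilon>0$ there is a local $\Gamma$-invariant unitary $u$ that maps the first vector to within $\varepsilon$ of $\Psi'$.

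\emph{Step 4: periodic cuts.} Let $N$ be a multiple of the period that exceeds the width of the strip and twice the size of $u$. Apply $u$ at all heights in $N\Z$, and let $\Phi$ be the GNS vector of the state obtained from $\varphi_1$. At each cut, $\Phi$ is within $\varepsilon$ of an $H$-eigenvector of the form $\Phi_-\otimes\xi\otimes\Phi_+$, since every other gate acts on one side only.

Consider the projection onto $\Phi_-\otimes\xi$ at one cut and the projection onto $\xi\otimes\Phi_+$ at the next. They commute with each other and with $H$. So $\Phi$ is within $O(\varepsilon)$ of a vector
\[
\Phi_-\otimes\xi\otimes v\otimes\xi\otimes\Phi_+,
\]
where $v$ is an $H$-eigenvector on the segment between the two bonds.

We impose two kinds of invariant constraints. At each cut we take the bond constraint of the two new sites. On each block between cuts we take the projection onto the span of the $\Gamma$-translates of $W\otimes v\otimes\overline W$. These constraints commute, and the new state violates each of them by $O(\varepsilon)$. They have a unique invariant solution. Grouping $|\Gamma|$ blocks together removes the character of $v$ and exhibits this solution as a realization of $\varphi_M$.

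\emph{Step 5: correction.} Gauge the gates and the constraints, include the outer constraints, and coarse-grain into $N\times N$ cells. By Remark~\ref{rem:coarse}, our state is $\Omega\circ\alpha$ with $\alpha$ $m_1$-local, where $m_1$ is independent of $\varepsilon$ and $N$. For small $\varepsilon$, Theorem~\ref{thm:rigid} gives an element of $\E_1$ that enforces all the constraints. By Lemma~\ref{lem:ungauge}, the result is $\Omega[\varphi_M]$.
\end{proof}

We need a way to pass from generators with tails to generators on a strip. For $\beta\in\E_1$ and large $w$, let $\beta_w$ be obtained by discarding the terms at distance more than $w/2$ from $Z_1$ and applying the tracial conditional expectation onto $\fA(Z_1^{+(w-3)})$ to the others. Summing over each row, we regard $\beta_w$ as an invariant generator on the chain $(-w,w)$. Its class is bounded independently of $w$, and it equals its own gauging. The difference $\beta-\beta_w$ is stretched exponentially small in $w$.

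\begin{lem}\label{lem:trivial}
If $M$ is transitive and $\Omega[\varphi_M]\approx\Omega$, then $M\sim C(G)$.
\end{lem}

\begin{proof}
Let $\Omega[\varphi_M]=\Omega\beta$ with $\beta\in\E_1$. In the strip $(-w,w)$ this state equals $\Omega[\varphi_{M_w}]$ with $M_w\sim M$, by Lemma~\ref{lem:star}. By \eqref{eq:duhamel}, the chain $\iota\beta_w$ violates the bond constraints of $M_w$ by $o(1)$ as $w\to\infty$. Apply Theorem~\ref{thm:rigid} on the chain, with symmetry $\Gamma$ and reference state $\iota$. For large $w$ it gives an invariant generator $K$ with $\iota\beta_wK=\varphi_{M_w}$.

An invariant generator preserves the stabilizer $H$ of a pure component. It also preserves the class $\mu$ of the projective action on a half-chain, because up to an inner automorphism it acts by equivariant automorphisms of the two halves \cite{KSY}. So $M_w$ and $C(G)$ have conjugate pairs $(H,\mu)$.
\end{proof}

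\begin{lem}\label{lem:mult}
Let $\sigma,\sigma'\in\cS_2$, and suppose that $\Omega\sigma^+\approx\Omega[\varphi_M]$ and $\Omega\sigma'^+\approx\Omega[\varphi_{M'}]$. Then $M*M'$ is transitive and $\Omega(\sigma\sigma')^+\approx\Omega[\varphi_{M*M'}]$.
\end{lem}

\begin{proof}
Choose $\rho\equiv\sigma^+$ and $\rho'\equiv\sigma'^+$ modulo $\E_1$ with $\Omega\rho=\Omega[\varphi_M]$ and $\Omega\rho'=\Omega[\varphi_{M'}]$. For a large multiple $L$ of the periods, put $\psi=\Omega\rho\,\tau^L\rho'$. Then $\psi\approx\Omega(\sigma\sigma')^+$, and $\psi=\Omega\circ\alpha$ with $\alpha$ $m$-local for an $m$ independent of $L$.

Let $\omega$ be the gauging of $\varphi_M$ near $0$, $\varphi_{M'}$ near $L$, and $\iota$ elsewhere. By Lemma~\ref{lem:star} and \eqref{eq:unit}, $\omega=\Omega[\varphi_N]$, where $N\cong(M*M')\otimes\End(V)$ for a linear representation $V$.

A box of side $L/4$ is far from at least one of the two defects. On it, $\omega$ agrees with the state of the other defect alone, and so does $\psi$, up to an error that is stretched exponentially small in $L$. Hence the violations of $\omega\circ\alpha^{-1}$ are stretched exponentially small. By \eqref{eq:close}, $\omega-\psi$ tends to zero uniformly on all boxes of side $10L$.

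Let $c\neq0$ be an invariant central projection of $N$, and let $c_y$ be its action on row $y$. Then
\[
\omega(\hat c_0)=\omega(\hat c_L)=\omega(\hat c_0\hat c_L)=\lambda\coloneqq\dim(cN)/\dim N .
\]
The possible values of $\lambda$ do not depend on $L$. Since $\psi$ clusters, $\lambda-\lambda^2\to0$. So $\lambda=1$, and $N$ is transitive.

Consequently $\omega$ is the only solution of its outer and gauged bond constraints. On $L\times L$ cells, $\psi$ violates these constraints by $o(1)$. Theorem~\ref{thm:rigid} gives $\psi\approx\omega$.
\end{proof}

\section{Homotopy Groups of \texorpdfstring{$\B$}{B}}\label{sec:groups}

For $z\in Z(G)$, let $b_z\in\cS_1$ multiply every horizontal edge between the columns $0$ and $1$ by $z$. For $\chi\in\widehat G$, let $b_\chi\in\cS_1$ apply $\chi(g_e)$ to every edge $e$ of column $0$. In both cases we use commuting single-edge terms. These are the string operators of the abelian anyons.

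\begin{prop}\label{prop:anyons}
The map $(z,\chi)\mapsto[b_zb_\chi]$ is an isomorphism $Z(G)\oplus\widehat G\to\pi_0\cS_1$. The map $\partial\colon\pi_1\cS_2\to\pi_0\cS_1$ is surjective.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:point} and Proposition~\ref{prop:drift}(ii), an element $\sigma\in\cS_1$ is in the identity component exactly when $\Omega\sigma^+$ is a vector state of $\cH$. The truncated strings multiply like their labels, so our map is a homomorphism. It is injective because a half-infinite string with a nontrivial label creates a state in a nontrivial anyon sector \cite{Kit,BV}.

For surjectivity, let $\sigma\in\cS_1$. Apply Theorem~\ref{thm:rigid} to the chain $\iota\sigma_w$, with blocks of $w$ rows as sites. We obtain an invariant generator $K$, which tends to zero as $w\to\infty$, such that $b=\sigma_wK$ fixes $\iota$. On $w\times w$ cells, the path from $\sigma$ through $\sigma_w$ to $\sigma_w\hat K$ consists of uniformly local automorphisms with violations $o(1)$. Correcting it gives $[\sigma]=[\hat b]$.

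The pure components $\iota_g$ of $\iota$ are labelled by the holonomy $g$ across the strip. The generator $b$ permutes them and commutes with left and right multiplication. So $\iota_gb=\iota_{gz}$ for a central $z$. Multiplying by $b_z^{\pm1}$, we may assume $z=1$.

The state $\iota_1$ is a product of bond states, and its stabilizer is the diagonal subgroup $G\subset\Gamma$. The state $\iota_1b^+$ has summable violations of the constraints defining $\iota_1$, so it is a vector state in the GNS space of $\iota_1$. It is $G$-invariant, so the vector transforms by a character $\chi$. By flatness, a half-infinite $\chi$-string acts on $\iota_1$ like the operator $\chi(g)^{\pm1}$, where $g$ is the holonomy along row $0$ from the left boundary to column $0$. This operator has charge $\chi^{\pm1}$. Multiplying $b$ on the left by $b_\chi^{\pm1}$, we may therefore assume $\chi=1$.

As in Step 3 of Proposition~\ref{prop:normal}, there is now a local invariant unitary $u$ with $\|(\iota b^+)\circ\Ad u-\iota\|<1$. Gauging does not increase norms, and two pure states at distance less than $2$ are equivalent. So $\Omega\hat b^+$ is a vector state of $\cH$, and $[\hat b]$ is trivial. This proves surjectivity.

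For the last claim we check the hypothesis of Lemma~\ref{lem:pump} for $b=b_z$ and $b=b_\chi$. After adding telescoping terms and relabelling, $b^{-1}\tau b$ is a sum of commuting local generators. They integrate to $U_v(z)^{\pm1}$ along a column in the first case, and to $\chi^{\pm1}$ of the plaquette holonomies in the second. Each of them fixes $\Omega$. Divide them into finitely many sparse periodic arrays, and contract each array by Lemma~\ref{lem:point}(iii).
\end{proof}

\begin{prop}\label{prop:brpic}
There is an isomorphism $\pi_0\cS_2\to\BrPic$ that sends $[\sigma]$ to the class of any transitive $M$ with $\Omega\sigma^+\approx\Omega[\varphi_M]$.
\end{prop}

\begin{proof}
Such an $M$ exists by Proposition~\ref{prop:normal}. Choose $M'$ in the same way for $\sigma^{-1}$. Lemmas~\ref{lem:mult} and \ref{lem:trivial} give $M*M'\sim C(G)\sim M'*M$. So $M$ is invertible, and its class is determined by $\sigma$. The class is constant on components of $\cS_2$ by Proposition~\ref{prop:lift}, and it is multiplicative by Lemma~\ref{lem:mult}.

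If $M\sim C(G)$, then $\Omega\sigma^+\in\B_1$ by Lemma~\ref{lem:compare}. Since $\pi_0\cS_1$ is finite, Proposition~\ref{prop:drift}(ii) shows that $[\sigma]$ is trivial. So the map is injective.

Finally, let $M$ be invertible with inverse $M'$, and realize $\varphi_M$ and $\varphi_{M'}$ in strips of width two. By Lemmas~\ref{lem:star} and \ref{lem:compare}, there are invariant generators $c,c'$ on a strip of width four with
\[
\iota c=\varphi_M*\varphi_{M'},\qquad\iota c'=\varphi_{M'}*\varphi_M .
\]
Put $C=\sum_n\tau^{4n}\hat c$ and $C'=\sum_n\tau^{4n+2}\hat c'$. Within each sum, different summands commute, because they share only edges on which they are diagonal. Both $\Omega C$ and $\Omega C'$ are the gauging of the alternating sequence $\dots,\varphi_M,\varphi_{M'},\varphi_M,\dots$. Hence $\sigma=CC'^{-1}\in\cS_2$.

Restricting both sums to $n\ge0$ gives a generator congruent to $\sigma^+$ modulo $\E_1$. It creates the pairs $(M,M')$ on the right half-plane and then removes the pairs $(M',M)$, leaving $\Omega[\varphi_M]$. So the map is surjective.
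\end{proof}

\begin{thm}\label{thm:main}
For the quantum double model of a finite group $G$,
\[
\pi_1\B\cong\BrPic,\quad\pi_2\B\cong\Q\oplus Z(G)\oplus\widehat G,\quad\pi_3\B\cong\Q^2,\quad\pi_4\B\cong\Z,
\]
and $\pi_n\B=0$ for $n\ge5$.
\end{thm}

\begin{proof}
The fundamental group is given by Propositions~\ref{prop:lift} and \ref{prop:brpic}. By Proposition~\ref{prop:anyons}, the sequence \eqref{eq:pi2} presents $\pi_2\B$ as an extension of $Z(G)\oplus\widehat G$ by $\Q$. It splits because $\Q$ is divisible. The remaining groups are given by Theorem~\ref{thm:general}.
\end{proof}

\section{The Fundamental Examples}\label{sec:examples}

\subsection{Families on the ancillas}

Let one ancilla in each $L\times L$ cell run over its Bloch sphere. This family represents $1/L^2$ in the subgroup $\Q\subset\pi_2\B$. Applying the pump of Lemma~\ref{lem:pump} to the Bloch sphere gives a family over $S^3$ on a line of ancillas. It is a version of the Chern number pump, which generates $\pi_3$ of the space of matrix product states in \cite{SQS}. Periodic arrays of such lines, in the two coordinate directions, generate $\pi_3\B\cong\Q^2$. Pumping the line across the plane gives a generator of $\pi_4\B$.

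For $G=1$ these are all the classes. Thus, apart from the rational groups due to periodicity, the trivial phase has the homotopy groups of a $K(\Z,4)$, as Kitaev's conjecture predicts.

\subsection{The toric code and other groups}

For $G=\Z/2$ we obtain
\[
\pi_1\B\cong\Z/2,\qquad\pi_2\B\cong\Q\oplus(\Z/2)^2 .
\]
The nontrivial loop corresponds to $M=M_2(\C)$, on which the two factors of $\Gamma$ act by anticommuting Pauli matrices. The chain $\varphi_M$ is the cluster state, and its gauging is the wall that exchanges $e$ and $m$. Every loop of states in the toric code phase is either contractible or homotopic to this one. The torsion classes in $\pi_2\B$ pump strings of $e$, $m$ and their composite across the plane.

The fundamental group need not be abelian. For the dihedral group of order eight it is the symmetric group $S_4$ \cite{NR}. It also sees more than the permutation of anyon labels. Some groups admit nontrivial braided autoequivalences of $\Rep D(G)$ that fix every simple object \cite{Dav}, and by Theorem~\ref{thm:main} each of these gives a noncontractible loop.

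\end{document}
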